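\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On sampling and optimising diluted Spin Glasses\\ using local algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known samplers for diluted \emph{spin-glasses} work at high temperature. In the glassy phase, a basic question is whether an efficient algorithm can even reach the right energy.

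We show that \emph{local algorithms} do so for the Edwards-Anderson model on $G(n,d/n)$, at every expected degree and every temperature. For any $\varepsilon>0$, a constant number of rounds of message passing produces a distribution whose relative entropy with respect to the Gibbs distribution is at most $\varepsilon n$. Consequently, the ground state energy, and also the maximum cut, can be reached to within $\varepsilon n$ in linear time. The same holds for random regular graphs of any even degree. It follows that, at even degree, random regular graphs have asymptotically the smallest maximum cut among all regular graphs of large girth.

We make no assumption about overlap gaps. Instead, we exploit a Lorentzian structure of the M\'ezard-Parisi recursion to show that each level of the optimal hierarchy can be rebuilt from sparse seeds in small steps. We then turn these steps into a distributed algorithm.
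\end{abstract}

\section{Introduction}

\emph{Diluted spin-glasses} are Gibbs distributions whose interactions have random signs and sit on the edges of a sparse random graph. They are the simplest models that combine frustration with bounded connectivity, and they serve as a test case for algorithms on random instances.

We consider the \emph{Edwards-Anderson}, or \emph{Viana-Bray}, model \cite{EA,VB}. For a graph $G=(V,E)$ on $n$ vertices, couplings $(J_e)_{e\in E}$ and inverse temperature $\beta>0$, let
\[
\mathcal H(\sigma)=\sum_{uv\in E}J_{uv}\sigma_u\sigma_v,\qquad \mu(\sigma)\propto e^{\beta\mathcal H(\sigma)},\qquad \sigma\in\{\pm1\}^V .
\]
The standard choice is to take the $J_e$ to be independent Gaussians. When every $J_e$ equals $-1$, maximising $\mathcal H$ is the Max-Cut problem.

Efthymiou and Zampetakis \cite{EZ24} proved that Glauber dynamics on $G(n,d/n)$ mixes rapidly for $\beta\le c/d$. The range was extended to $\beta\le c/\sqrt d$ by Liu, Mohanty, Rajaraman and Wu \cite{LMRW} for $\pm1$ couplings, and in \cite{EZ26} for Gaussian ones. For the antiferromagnet on random regular graphs, approximate counting is now possible up to the Kesten-Stigum threshold \cite{BHLLR,CWZ}. All these results concern the replica symmetric phase.

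At low temperature, the free energy is given by the hierarchical formula of M\'ezard and Parisi \cite{MP}. Its upper bound is due to \cite{FL,PT}, and the matching bound for Poisson degrees appears in the recent preprint \cite{OAI}. The formula does not say whether typical energies can be reached efficiently.

The natural candidates are \emph{local algorithms}. Hatami, Lov\'asz and Szegedy \cite{HLS} conjectured that they are optimal for all local optimisation problems on random regular graphs. This is false for independent sets \cite{GS}, and for Max-Cut on dense enough sparse hypergraphs of even arity at least four \cite{CGPR}. Neither obstruction covers Max-Cut, or the spin-glass, on graphs.

On the positive side, Subag \cite{Sub} and Montanari \cite{Mon} optimise mean-field spin-glasses that have no \emph{overlap gap}. The work closest to ours is by El Alaoui, Montanari and Sellke \cite{EMS23}. They give a local algorithm for Max-Cut on locally tree-like $k$-regular graphs. By \cite{DMS}, it is optimal on random graphs up to an error $o(\sqrt k)\,n$ as $k\to\infty$, provided that the Sherrington-Kirkpatrick model has no overlap gap. Here we obtain an error $\varepsilon n$ at \emph{fixed} degree, at all temperatures, and with no such hypothesis.

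\subsection{Results}
A \emph{local algorithm} gives independent random labels to the vertices and edges. It computes each spin from the labels and couplings within a fixed distance. Our algorithms exchange messages from a finite alphabet for a constant number of rounds, so they run in time $O(|V|+|E|)$. We write $\nu$ for the law of the output, given the graph and the couplings.

\begin{theorem}\label{thm:main}
Let $G$ be either $G(n,d/n)$ with $d>0$, or a uniformly random $k$-regular graph with $k$ even. Let the couplings be i.i.d.\ with $\E|J|<\infty$, and suppose that their law is either symmetric or supported on $(-\infty,0]$.

For every $\beta>0$ and $\varepsilon>0$ there is a local algorithm such that, with probability $1-o(1)$ over the graph and the couplings,
\[
\KL(\nu\,\|\,\mu)\le\varepsilon n .
\]
\end{theorem}

\begin{corollary}\label{cor:gs}
In the same setting, for every $\varepsilon>0$ there is a local algorithm such that $\E_\nu\mathcal H\ge\max_\sigma\mathcal H(\sigma)-\varepsilon n$ with probability $1-o(1)$. In particular, local algorithms find asymptotically maximum cuts in these graphs.
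\end{corollary}

Let $\mathrm{mc}_k$ be the limit of $\frac1n\E\,\mathrm{MaxCut}$ for the random $k$-regular graph, which exists by \cite{BGT}.

\begin{theorem}\label{thm:girth}
For every even $k$ and $\varepsilon>0$ there is $g$ such that the following is true.

Every $k$-regular graph on $n$ vertices of girth at least $g$ has a cut of size at least $(\mathrm{mc}_k-\varepsilon)n$. More generally, for any signs $J_e=\pm1$ on such a graph, a local algorithm achieves $J_{uv}\sigma_u\sigma_v=1$ on at least $(\mathrm{mc}_k-\varepsilon)n$ edges in expectation.
\end{theorem}

Theorem~\ref{thm:girth} is the exact form, at even degree, of the extremal property of random regular graphs suggested in \cite{EMS23}.

Three limitations should be noted. First, the guarantee in Theorem~\ref{thm:main} is much weaker than sampling in total variation. It says that the output has the correct free energy. One should not expect much more from a local algorithm, since in the mean-field model stable algorithms fail at low temperature even in Wasserstein distance \cite{EMS22}. Second, we obtain no bound on the number of rounds in terms of $\varepsilon$. Third, our proof does not cover odd degrees.

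\section{Approach}

\subsection{The tree measure}
The interpolation method bounds the free energy from above by a functional $\cP$ of a hierarchical cavity field with $L$ levels. We minimise $\cP$ exactly, for a fixed fine grid of Parisi parameters. The minimiser defines a measure on the infinite tree in which the spins are revealed one level at a time. As in \cite{Sub,Mon}, the algorithm descends through these levels. The upper bound is the only deep result that we quote.

\subsection{Positivity}
Kernels of the form $1-\ip{u}{u'}$ are preserved by averaging and by fractional powers. The latter fact is classical \cite{Bap,MoP}. Hence the whole M\'ezard-Parisi recursion preserves them. A vertex of even degree is such a kernel between its two halves. We deduce that the information held at a vertex has nonnegative second and \emph{fourth} derivatives as we reveal a level. This replaces the assumption of no overlap gap.

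\subsection{Regenerating a level}
We cut a small fraction of the edges and use their labels as seeds. We then ask whether the seeds determine the whole level. This is a question of endogeny, in the sense of \cite{AB}. We study it with a potential function of the kind used in coding theory \cite{KYMP}.

If the seeds did not determine the level, there would be two stable critical points of the potential. The fourth derivative rules this out. The second derivative then shows that information spreads from the seeds in small steps.

\subsection{From small steps to an algorithm}
Because the steps are small, a vertex can simulate its own neighbourhood almost perfectly by talking to its neighbours. Naively, the small errors would multiply from round to round. We prevent this by a causal form of rejection sampling, similar in spirit to correlated sampling \cite{Hol}. Each vertex lies with small probability, in such a way that its messages have \emph{exactly} the prescribed law.

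\section{Basic Notions}

\subsubsection*{Free energy:}
Put $\theta_e=\tanh(\beta J_e)$ and $Z_G=2^{-n}\sum_\sigma\prod_{uv}(1+\theta_{uv}\sigma_u\sigma_v)$. For any law $\nu$,
\begin{equation}\label{eq:gibbs}
\KL(\nu\|\mu)=\log Z_G-\sum_{uv}\E_\nu\log(1+\theta_{uv}\sigma_u\sigma_v)+\KL(\nu\|\mathrm{unif}).
\end{equation}

\subsubsection*{Parameters:}
Outside Theorem~\ref{thm:interp} and Section~\ref{sec:main}, $k$ is even and $\theta\not\equiv0$ is a symmetric random variable with finitely many values in $(-1,1)$. The constants $C,c>0$, and those in $O(\cdot)$, depend only on $k$ and $\max|\theta|$. For small $\delta>0$, let $r=1-\delta$ and $N=\lceil\delta^{-1/2}\rceil$. Choose $L>N$ with $r^L\le\delta^2$, and set
\[
m_0=0,\qquad m_l=r^{L+1-l}\quad(1\le l\le L+1).
\]

\subsubsection*{Cascades:}
Consider a filtration $\cF_0\subset\dots\subset\cF_L$ and an $\cF_L$-measurable $K>0$ with $|\log K|\le C$. Define
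\[
K_L=K,\qquad K_{l-1}=\E[K_l^{m_l}\mid\cF_{l-1}]^{1/m_l},\qquad\Psi(K)=\E\log K_0,
\]
\[
D_l=\prod_{j=1}^l\Big(\frac{K_j}{K_{j-1}}\Big)^{m_j}=W_lK_l^{m_l},\qquad W_l=\prod_{j=0}^{l-1}K_j^{m_j-m_{j+1}} .
\]
The process $(D_l)$ is a martingale with $D_0=1$. The measure with density $D_L$ is the \emph{tilt by $K$}, and we write $\E_D$ for its expectation. The following facts are immediate by induction.
\begin{enumerate}
\item[(C1)] The variables $K_l,W_l,D_l$ lie in $[c,C]$, whatever $L$ is.
\item[(C2)] Let $K,a,b$ be $\cF_l$-measurable, and write $a_j=\E_D[a\mid\cF_j]$, and similarly $b_j$. At $s=t=0$,
\[
\partial_s\Psi(Ke^{sa+tb})=\E_Da,\qquad\partial_s\partial_t\Psi(Ke^{sa+tb})=m_l\E_D[ab]-\sum_{j<l}(m_{j+1}-m_j)\E_D[a_jb_j].
\]
\item[(C3)] If $K=zK'$, then $K_l=z_lK'_l$, where the cascade of $K'$ is computed under the tilt by $z$. Hence the densities multiply and the values of $\Psi$ add.
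\end{enumerate}

\subsubsection*{Legs \& Types:}
A \emph{leg} is a filtered probability space with an $\cF_L$-measurable spin $s=\pm1$. Its \emph{types} are
\[
X_L=s,\qquad X_{l-1}=\mathrm{Law}(X_l\mid\cF_{l-1}).
\]
They take values in compact spaces of iterated probability measures. The law $\zeta$ of $X_0$ is called the \emph{law of the leg}. Every $\zeta$ occurs, through the Markov chain $X_0\sim\zeta$, $X_l\sim X_{l-1}$.

\subsubsection*{Edge \& Vertex:}
On independent legs, with the product filtration, consider
\[
K^e=1+\theta ss',\qquad K^v=\prod_{i=1}^k(1+\theta_i\sigma s_i).
\]
The couplings are independent copies of $\theta$, known at level $0$. The spin $\sigma$ is uniform and enters the filtration at level $\lambda$. Here $\lambda$ is uniform on $\{L-N,\dots,L-1\}$ and is known at level $0$. All these variables are independent.

At level $l$, both cascades depend on the legs only through their types $X_l$, and they do so continuously. So $\Psi_e=\Psi(K^e)$ and $\Psi_v=\Psi(K^v)$ are continuous multilinear functions of the laws of the legs. Writing $\zeta^j$ for $j$ copies of an argument, we set
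\[
\cP(\zeta)=\Psi_v(\zeta^k)-\tfrac k2\Psi_e(\zeta,\zeta).
\]

Take $k-1$ legs of law $\zeta$, together with $\lambda$, $\sigma$ and $\theta_1,\dots,\theta_{k-1}$, and tilt by $z=\prod_{i<k}(1+\theta_i\sigma s_i)$. This gives the \emph{outgoing leg}, whose spin is $\sigma$. Call its law $\BP\zeta$. By (C3),
\begin{equation}\label{eq:bp}
\Psi_v(\zeta^{k-1},\zeta')=\Psi(z)+\Psi_e(\BP\zeta,\zeta')\qquad\text{for all }\zeta'.
\end{equation}

\subsubsection*{Lorentzian kernels:}
A kernel is \emph{Lorentzian} if it has the form
\[
w(x)w(x')\big(1-\ip{u(x)}{u(x')}\big),
\]
where $w>0$ and $u$ takes values in a separable Hilbert space, with $\sup|u|<1$. Averaging over $x$ and $x'$ preserves this form, with $w$ replaced by $\E w$ and $u$ by $\E[wu]/\E w$.

For $0<p<1$ we have $(1-t)^p=1-\sum_{j\ge1}c_jt^j$ with all $c_j>0$. So the $p$-th power of a Lorentzian kernel is Lorentzian, with $u$ replaced by $\bigoplus_j\sqrt{c_j}\,u^{\otimes j}$. Expanding in the same way, its negative powers are positive semidefinite. Its logarithm has the form $a(x)+a(x')-\ip{\tilde u(x)}{\tilde u(x')}$.

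\begin{lemma}\label{lem:lor}
\begin{enumerate}
\item[(a)] Write $\theta=-|\theta|\epsilon\epsilon'$, and multiply the spins of the two legs by the independent uniform signs $\epsilon,\epsilon'$. Given $|\theta|$, every $(K^e_l)^{m_{l+1}}$ is Lorentzian, and
\[
(K_l^e)^{m_l}=1-\ip{u_l}{u_l'}\quad(l\ge1),\qquad\log K_0^e=-\ip{u_0}{u_0'}.
\]
Here $|u_l|\le C$, and $u_l$ is a function of the level-$l$ type of the signed leg. For $\theta\ne0$ this function is injective, and $\E u_0$ determines the law of the signed leg.
\item[(b)] Split the legs of the vertex into two halves, and reverse the signs of the $\theta_i$ in the second half. Given $\lambda$, every $(K_l^v)^{m_{l+1}}$ with $l<\lambda$ is a Lorentzian kernel between the halves.
\end{enumerate}
\end{lemma}

The proof appears in Section~\ref{sec:rest}.

\subsubsection*{The interpolation bound:}
We use the following result, proved in \cite{FL,PT} for $G(n,d/n)$ and in \cite{LO} for prescribed degrees.

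\begin{theorem}\label{thm:interp}
Let $G$ be $G(n,d/n)$ and $\mathbf d\sim\mathrm{Poisson}(d)$, or let $G$ be a random $k$-regular graph and $\mathbf d=k$. Let the $\theta_e$ be i.i.d., bounded away from $\pm1$, with $\E(-\theta)^j\ge0$ for all $j\ge1$. For independent legs of any common law, with $\mathbf d$ and the couplings known at level $0$,
\[
\limsup_{n\to\infty}\frac1n\E\log Z_G\le\Psi\Big(\frac12\sum_{\sigma=\pm1}\prod_{i\le\mathbf d}(1+\theta_i\sigma s_i)\Big)-\frac{\E\mathbf d}2\,\Psi(1+\theta ss').
\]
\end{theorem}

The cited statements are for multigraphs and for cavity magnetisations in $(-1,1)$. The form above follows by continuity and the usual concentration of $\log Z_G$.

\section{The Tree Measure \& Its Structural Properties}

\begin{proposition}\label{prop:tree}
The functional $\cP$ has a minimiser $\zeta$ that is invariant under spin flip and satisfies $\BP\zeta=\zeta$. Moreover, there is a leg $(\Omega,(\cF_l),\PP)$ of law $\zeta$ with the following properties.
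\begin{enumerate}
\item A point of $\Omega$ is a labelled infinite rooted $(k-1)$-ary tree. Each vertex $v$ carries types $(X^v_l)_{l\le L}$ and a level $\lambda_v$. Each edge carries a coupling $\theta_e$ and an independent uniform variable $U_e\in[0,1]$.
\item Let $\cF_{-1}$ be generated by the \emph{marks} $\lambda_v,\theta_e,U_e$. Then $\cF_l$ is generated by $\cF_{-1}$ and all $X^v_j$ with $j\le l$. The types of the leg are those of the root.
\item The outgoing leg built from $k-1$ independent copies of $\PP$ is again $\PP$.
\end{enumerate}
\end{proposition}

The proof appears in Section~\ref{sec:rest}. From now on, all legs are copies of $\PP$ unless stated otherwise. Note that the spin of this leg is $\cF_{L-1}$-measurable.

Let $\QQ$ be the tilt by $K^v$. It is a measure on the labelled $k$-regular tree. By (C3) and property (3), if we view $\QQ$ from any edge at the root, it is the tilt of $\PP\otimes\PP$ by $K^e$.

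\subsubsection*{Information at one level:}
Fix $0\le l<L$. A \emph{field} is a $\sigma$-algebra between $\cF_{l-1}$ and $\cF_l$. For $K=K^e$ or $K=K^v$, put
\[
(Z,\,W,\,\Theta(x))=\begin{cases}(K_l^{m_l},\ W_l,\ x\log x)&\text{if }l\ge1,\\ (\log K_0,\ 1,\ x^2/2)&\text{if }l=0.\end{cases}
\]
Given one field on each leg, define
\[
H_e(\cA,\cB)=\E\big[W\,\Theta(\E[Z\mid\cA,\cB])\big],\qquad H_v(\cA_1,\dots,\cA_k)=\E\big[W\,\Theta(\E[Z\mid\cA_1,\dots,\cA_k])\big].
\]
The expectations are under the product measure. We always condition on the couplings. At the vertex we also condition on $\lambda$, and on $\sigma$ if $\lambda\le l$. For $l\ge1$ we have $WZ=D_l$. So $H$ is, up to an additive constant, the relative entropy of $\QQ$ with respect to the product measure on the given fields.

We extend $H_e$ and $H_v$ multilinearly to formal linear combinations of fields. A combination is \emph{null} if its coefficients sum to zero. For null $\eta,\eta'$ we write
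\[
\ip{\eta}{\eta'}=H_e(\eta,\eta'),\qquad\|\eta\|^2=\ip\eta\eta .
\]

\subsubsection*{Seeds:}
Given $\kappa\in(0,1)$, call an edge \emph{cut} if $U_e<\kappa$. Let $\sT(\cA_1,\dots,\cA_{k-1})$ be the field generated by
\begin{itemize}
\item the marks at the root, and the root spin if $\lambda\le l$,
\item $\cF_l$ on the $i$-th subtree if its edge is cut, and $\cA_i$ on that subtree otherwise.
\end{itemize}
Write $\sT\cA=\sT(\cA,\dots,\cA)$, so that $\sT\cF_l=\cF_l$. Set $\cA_{l,n}=\sT^n\cF_{l-1}$; this sequence increases with $n$. For a convex combination $\pi$ of fields, put $\hat\pi=\kappa\cF_l+(1-\kappa)\pi$.

\begin{lemma}\label{lem:H}
Let $\eta$ be null and let $\pi$ be a convex combination of fields.
\begin{enumerate}
\item[(a)] $H_e$ and $H_v$ increase with each field, and are continuous along increasing sequences of fields.
\item[(b)] $H_v(\hat\cA_1,\dots,\hat\cA_{k-1},\eta)=H_e(\sT(\cA_1,\dots,\cA_{k-1}),\eta)$.
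\item[(c)] $\|\eta\|^2\ge0$, and $H_v(\eta^{2j},\pi^{k-2j})\ge0$ for $1\le j\le k/2$.
\item[(d)] For a field $\cA$, let $\Gamma_{|\theta|}$ be the mean of the covariance operator $\mathrm{Cov}(u_l\mid\cA,\epsilon)$, given $|\theta|$. Then $\E\|\Gamma_{|\theta|}\|_{\rm HS}^2\le C\|\cF_l-\cA\|^2$.
\end{enumerate}
\end{lemma}

The proof appears in Section~\ref{sec:rest}. The two structural results are the following. Both hold for all sufficiently small $\delta$.

\begin{theorem}\label{thm:regen}
There is $\kappa\in[\sqrt\delta,2\sqrt\delta]$ such that $\bigvee_n\cA_{l,n}=\cF_l$, up to null sets, for every $0\le l<L$.
\end{theorem}

Fix such a $\kappa$. Let $\mathsf e=\E_\QQ\log(1+\theta_1\sigma s_1)$. Let $h_l$ be the $\QQ$-expectation of $\mathbf 1\{\lambda=l\}$ times the relative entropy, with respect to the uniform law, of the conditional law of $\sigma$ given level $l-1$.

\begin{theorem}\label{thm:steps}
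We have
\[
\sum_{l=1}^{L-1}\sum_{n\ge0}\|\cA_{l,n+1}-\cA_{l,n}\|^2\le C\delta^{1/4}\qquad\text{and}\qquad\frac k2\,\mathsf e-\sum_lh_l\ge\cP(\zeta)-C\sqrt\delta .
\]
\end{theorem}

These theorems are proved in Sections~\ref{sec:regen} and~\ref{sec:steps}.

\section{Local Simulation of the Tree Measure}

\begin{theorem}\label{thm:sim}
On the $k$-regular tree with i.i.d.\ couplings $\theta_e$, there is a message passing algorithm with finitely many rounds and a finite alphabet such that the following is true.

Each vertex $v$ draws its spin once, using a fresh coin that is used for nothing else. The round is chosen at the start, and the bias of the coin depends on the past. If $\xi_v$ is the relative entropy of this coin with respect to the uniform law, then for adjacent $u,v$,
\[
\frac k2\,\E\log(1+\theta_{uv}\sigma_u\sigma_v)-\E\xi_v\ge\cP(\zeta)-C\delta^{1/16}.
\]
\end{theorem}

The proof appears in Section~\ref{sec:sim}.

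\section{Optimality of Local Algorithms - Proof of Theorem \ref{thm:main}}\label{sec:main}

Replacing the couplings by $\tilde J$ changes $\KL(\nu\|\mu)$ by at most $2\beta\sum_e|J_e-\tilde J_e|$. So we may round them to finitely many values, keeping their law symmetric or nonpositive. In both cases $\E(-\theta)^j\ge0$ for all $j$. The case $J\equiv0$ is trivial.

The algorithm begins with a gauge step. Each vertex draws a uniform sign $\tau_v$, works with the couplings $\tau_u\tau_v\theta_{uv}$, and multiplies its final spin by $\tau_v$. On a tree, the new signs are i.i.d.\ uniform, whatever the original signs were. We take $\zeta$ to be the minimiser for the symmetrised coupling law.

\subsubsection*{Regular graphs:}
Since $\zeta$ is flip invariant, the bound in Theorem~\ref{thm:interp} does not depend on the signs of the couplings. It differs from $\cP(\zeta)$ only in the level at which $\sigma$ is averaged.

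In both versions, the cascade at level $\lambda-1$ is an iterated power mean of $K^v$ with exponents in $[m_\lambda,1]$. Also $m_\lambda\ge r^{N+1}=1-O(\sqrt\delta)$. By monotonicity of power means, the two versions differ by $O(\sqrt\delta)$. As $\log Z_G$ is concentrated, with probability $1-o(1)$ we have
\begin{equation}\label{eq:ub}
\tfrac1n\log Z_G\le\cP(\zeta)+C\sqrt\delta .
\end{equation}

Now run the algorithm of Theorem~\ref{thm:sim}. Condition on all randomness other than the spin coins, and expose the spins in the order in which they are drawn. Each bias is then a function of the earlier spins. The chain rule and convexity of relative entropy give
\[
\KL(\nu\|\mathrm{unif})\le\sum_v\E\xi_v .
\]
Thus \eqref{eq:gibbs} bounds $\KL(\nu\|\mu)$ by $\log Z_G$ minus a sum of bounded functions of neighbourhoods of fixed radius. By local convergence to the tree, this sum divided by $n$ converges in probability to the left side in Theorem~\ref{thm:sim}. With \eqref{eq:ub}, we get $\KL(\nu\|\mu)\le C\delta^{1/16}n$ with probability $1-o(1)$.

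\subsubsection*{The graph $G(n,d/n)$:}
Take a large even $k>d$. Use the coupling law that equals the given one with probability $d/k$, and is $0$ otherwise. In this paragraph $o_k(1)$ denotes terms that tend to $0$ as $k\to\infty$, uniformly in $\delta$.

Adding a leg changes the vertex term in Theorem~\ref{thm:interp} by at most $-\log(1-\max|\theta|)$. So replacing $\mathrm{Poisson}(d)$ by $\mathrm{Bin}(k,d/k)$ changes it by $o_k(1)$. Hence \eqref{eq:ub} holds with an extra $o_k(1)$.

Let $\mathsf b_j$ and $\mathsf p_j$ be the binomial and Poisson probabilities, and put $\alpha=(1-d/k)^{d+1}$. For $j\le k$,
\[
\frac{\mathsf b_j}{\mathsf p_j}=e^d(1-d/k)^k\prod_{i<j}\frac{1-i/k}{1-d/k}\le\frac1\alpha .
\]
A vertex of degree $j$ declares itself \emph{good} with probability $\alpha\mathsf b_j/\mathsf p_j$. Other vertices output uniform spins. A good vertex pads its degree to $k$ with edges of coupling $0$. Behind each padding edge, and in place of each neighbour that is not good, it privately simulates an independent $(k-1)$-ary tree of the required finite depth. Then we run Theorem~\ref{thm:sim}.

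On the Poisson tree, the root is good with probability $\alpha$, and in that case it has binomial degree. The two degree laws have the same mean. So each neighbour is also good with probability $\alpha$, and in that case it has size-biased binomial degree. Therefore a good vertex sees exactly the $k$-regular tree with i.i.d.\ couplings.

The expected number, per vertex, of edges with an endpoint that is not good is $o_k(1)$. The previous argument now gives $\KL(\nu\|\mu)\le(o_k(1)+C\delta^{1/16})n$. Choose first $k$ and then $\delta$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:gs} and Theorem~\ref{thm:girth}]
The entropy of $\nu$ is at most $n\log2$, so
\[
\beta\,\E_\nu\mathcal H\ge\beta\max\mathcal H-n\log2-\KL(\nu\|\mu).
\]
Taking $\beta$ large proves the corollary.

Apply the corollary with $J\equiv-1$ on the random $k$-regular graph. On the tree, the resulting algorithm cuts each edge with probability at least $\frac2k(\mathrm{mc}_k-\varepsilon)$. By the gauge step, the probability that $J_{uv}\sigma_u\sigma_v=1$ is the same for all signs. It is also the same on every $k$-regular graph of large enough girth.
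\end{proof}

\section{Proof of Theorem \ref{thm:regen}}\label{sec:regen}

Fix the level $l$. Minimality of $\zeta$ enters through the following stability estimate, which we prove in Section~\ref{sec:stab}.

\begin{proposition}\label{prop:stab}
For every field $\cA$ and $\rho=\cF_l-\cA$,
\[
(k-1)H_v(\rho^2,\cF_l^{k-2})\le(1+C\delta)\|\rho\|^2 .
\]
\end{proposition}

Define the potential
\[
f(\pi)=H_v(\hat\pi^k)-\tfrac k2(1-\kappa)H_e(\pi,\pi).
\]
By Lemma~\ref{lem:H}(b), its derivatives in a null direction $\eta$ are
\begin{align}
f'(\cA)[\eta]&=k(1-\kappa)\ip{\sT\cA-\cA}{\eta},\label{eq:f1}\\
f''(\pi)[\eta,\eta]&=k(1-\kappa)\big[(k-1)(1-\kappa)H_v(\eta^2,\hat\pi^{k-2})-\|\eta\|^2\big].\label{eq:f2}
\end{align}

Let $\cA^\kappa=\bigvee_n\cA_{l,n}$. It is generated by $\cF_{l-1}$, the spins of the vertices with $\lambda_v=l$, and the level-$l$ types behind cut edges. Hence $\sT\cA^\kappa=\cA^\kappa$, and $\cA^\kappa$ increases with $\kappa$.

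The function $F_l(\kappa)=H_e(\cA^\kappa,\cF_l)$ is therefore monotone. Choose $\kappa\in[\sqrt\delta,2\sqrt\delta]$ at which $F_0,\dots,F_{L-1}$ are all differentiable. Write $\cA=\cA^\kappa$ and $\rho=\cF_l-\cA$. Suppose, for a contradiction, that $\|\rho\|>0$.

\subsubsection*{The field $\cA$ is unstable:}
Let $g(t)=f(\cA+t\rho)$ for $t\in[0,1]$. Both endpoints are fixed by $\sT$, so \eqref{eq:f1} gives $\int_0^1g''=g'(1)-g'(0)=0$. Since $\kappa\ge\sqrt\delta$, Proposition~\ref{prop:stab} gives $g''(1)<0$. By Lemma~\ref{lem:H}(c), $g''''\ge0$, so $g''$ is convex. Thus $0\le\frac12(g''(0)+g''(1))$, and so $g''(0)>0$. That is,
\begin{equation}\label{eq:unst}
(k-1)(1-\kappa)H_v(\rho^2,\hat\cA^{k-2})>\|\rho\|^2 .
\end{equation}

\subsubsection*{Instability contradicts differentiability:}
Extend $\sT$ multilinearly. For null $\eta$, put $\Lambda\eta=\sum_{i<k}\sT(\cA,\dots,\eta,\dots,\cA)$, with $\eta$ in position $i$. By Lemma~\ref{lem:H}(b),
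\[
\ip{\Lambda\eta}{\eta'}=(k-1)(1-\kappa)H_v(\eta,\eta',\hat\cA^{k-2}),
\]
so $\Lambda$ is symmetric. Let $S_n=\ip{\Lambda^n\rho}{\rho}$. Cauchy-Schwarz gives $S_n^2\le S_0S_{2n}$, and \eqref{eq:unst} says that $S_1>S_0>0$. Hence $S_{2^j}\ge S_0(S_1/S_0)^{2^j}\to\infty$.

On the other hand, raise the cutting probability from $\kappa$ to $\kappa+h$ on the edges at depth $n$ only. This gives a field between $\cA$ and $\cA^{\kappa+h}$. The value of $H_e(\cdot,\cF_l)$ at this field is a polynomial in $h$. Its derivative at $0$ is $H_e(\Lambda^n\rho,\cF_l)/(1-\kappa)$.

Now $\Lambda^n\rho$ is a sum of differences $\cA'-\cA$ with $\cA'\supset\cA$. By Lemma~\ref{lem:H}(a), both $H_e(\Lambda^n\rho,\cF_l)$ and $H_e(\Lambda^n\rho,\cA)$ are nonnegative, and their difference is $S_n$. So $F_l'(\kappa)\ge S_n$ for every $n$, a contradiction.

\medskip
Thus $\|\rho\|=0$. By Lemmas~\ref{lem:H}(d) and~\ref{lem:lor}(a), the root type $X_l$ is $\cA$-measurable. The subtree at any vertex has a law that is absolutely continuous with respect to $\PP$. So the same conclusion holds for every $X_l^v$, and $\cA=\cF_l$. \qed

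\subsection{Proof of Proposition \ref{prop:stab}}\label{sec:stab}
Add to the leg an independent coin of bias $s$, revealed at level $l$. If it shows heads, replace $\cF_l$ by $\cA$. The remaining information is then postponed to level $l+1$. Let $\zeta_s$ be the law of this leg.

By \eqref{eq:bp}, $\Psi_v(\zeta^{k-1},\zeta_s)-\Psi_e(\zeta,\zeta_s)$ does not depend on $s$. So the first derivative of $\cP(\zeta_s)$ vanishes at $0$, and the single-leg terms cancel in its second derivative. Minimality gives
\begin{equation}\label{eq:hess}
(k-1)\,\partial_1\partial_2\Psi_v\ge\partial_1\partial_2\Psi_e ,
\end{equation}
where $\partial_i$ is the derivative at $0$ in the bias of leg $i$.

We treat the edge and the vertex together. Write $H$ for $H_e(\rho,\rho)$ or $H_v(\rho^2,\cF_l^{k-2})$, respectively. Let $\E_i$ be the conditional expectation that takes leg $i$ from $\cF_l$ to $\cA$. Decompose
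\[
Z=\bar Z+Z^1+Z^2+Z^{12},\qquad\bar Z=\E_1\E_2Z,\quad Z^1=\E_2Z-\bar Z,\quad Z^2=\E_1Z-\bar Z .
\]
Let $v_1,v_2,v_{12}$ be the $\E_1\E_2$-averages of the squares of $Z^1,Z^2,Z^{12}$. Put
\[
V=\E v_{12}+\max_{0\le j\le l}\E\big[\E[v_1\mid\cF_j]\,\E[v_2\mid\cF_j]\big],
\]
where $\cF_j$ now denotes level $j$ of the whole edge or vertex.

\subsubsection*{Step 1: the mixed derivative.}
Let $l\ge1$. Postponing leg $1$, leg $2$, or both, replaces $Z_{00}=Z$ by
\[
Z_{10}=(\E_1Z^{1/p})^p,\qquad Z_{01}=(\E_2Z^{1/p})^p,\qquad Z_{11}=(\E_1\E_2Z^{1/p})^p,
\]
with $p=r$. For general $p\in[r,1]$ set $M(p)=\E[W(Z_{00}-Z_{10}-Z_{01}+Z_{11})]$.

The variable $K_{l-1}^{m_l}$ is affine in each bias. Its derivative in the first bias is $a_1=\E[Z_{10}-Z\mid\cF_{l-1}]$. Since $(\E_1Z^{1/r})^r-\E_1Z=O(\delta\operatorname{Var}_1Z)$, we have $|a_1|\le C\delta\,\E[v_1+v_{12}\mid\cF_{l-1}]$. The same holds for the second leg. Therefore (C1) and (C2) give
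\[
m_l\,\partial_1\partial_2\Psi=M(r)+O(\delta^2V).
\]
Direct differentiation shows that $M(1)=0$ and $M'(1)=H$.

We claim that $|M''(p)|\le CV$. Replace $Z$ by
\[
Z(s,t)=\bar Z+sZ^1+tZ^2+stZ^{12},\qquad s,t\in[0,1].
\]
This is a convex combination of $Z,\E_1Z,\E_2Z$ and $\bar Z$, so it stays in $[c,C]$. The resulting function $M(p;s,t)$ vanishes at $s=0$. So does its $s$-derivative, because $\E_1\partial_sZ=0$. The same is true in $t$. Hence
\[
|M''(p)|\le\sup_{s,t}|\partial_s^2\partial_t^2\partial_p^2M|.
\]
Each term of this derivative is at most a constant times the mean absolute value of a product of one of the forms
\[
\partial_sZ\,\partial_sZ\,\partial_tZ\,\partial_tZ,\qquad Z^{12}\,\partial_sZ\,\partial_tZ,\qquad Z^{12}Z^{12}.
\]
The factors are evaluated at equal or conditionally independent copies of the legs. By the AM-GM inequality and boundedness, each such mean is at most $C\,\E[v_{12}+v_1v_2]$. This proves the claim, and so
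\[
m_l\,\partial_1\partial_2\Psi=-\delta H+O(\delta^2V).
\]

For $l=0$, take instead $Z_{10}=p^{-1}\log\E_1e^{pZ}$, and similarly $Z_{01}$ and $Z_{11}$. Then $\partial_1\partial_2\Psi=M(m_1)$ exactly. Here $M(0)=0$ and $M'(0)=-\frac12\E v_{12}=-H$. The bound on $M''$ is proved as before, so $\partial_1\partial_2\Psi=-m_1H+O(m_1^2V)$.

In both cases, \eqref{eq:hess} yields
\begin{equation}\label{eq:almost}
(k-1)H_v(\rho^2,\cF_l^{k-2})\le\|\rho\|^2+C\delta(V_v+V_e),
\end{equation}
where $V_v$ and $V_e$ are the values of $V$ for the vertex and the edge.

\subsubsection*{Step 2: the bound $V\le C(H+\|\rho\|^2)$.}
By (C3) and Lemma~\ref{lem:lor}(a), $Z$ is an affine function of the vector $u_l$ of leg $1$. Its coefficient is bounded, and involves neither leg $1$ nor the sign attached to it. Thus $v_1=\ip{a}{\Sigma_1a}$, where $\Sigma_1=\mathrm{Cov}(u_l\mid\cA,\epsilon)$ on leg $1$, $|a|\le C$, and $a$ does not involve leg $1$. Likewise $v_2=\ip{a'}{\Sigma_2a'}$.

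Write $\E[\E[v_1\mid\cF_j]\E[v_2\mid\cF_j]]$ as the mean of $v_1$ in one copy of the system times $v_2$ in a second copy, the copies being conditionally independent given $\cF_j$. Let $x$ be the two copies of the signed leg $1$, and $y$ those of the signed leg $2$. Given everything else, $x$ and $y$ are independent. So the conditional mean is the Hilbert-Schmidt inner product
\[
\Big\langle\E\big[\Sigma_1(x)\otimes a'(x)a'(x)^\top\big],\ \E\big[a(y)a(y)^\top\otimes\Sigma_2(y)\big]\Big\rangle .
\]
With $\tilde x$ an independent copy of $x$, the squared norm of the first factor is
\[
\E\big[\operatorname{tr}(\Sigma_1(x)\Sigma_1(\tilde x))\,\ip{a'(x)}{a'(\tilde x)}^2\big]\le C\|\E\Sigma_1\|_{\rm HS}^2 ,
\]
because the trace is nonnegative. The second factor is bounded in the same way. By Lemma~\ref{lem:H}(d), the maximum in $V$ is at most $C\|\rho\|^2$. The case $j=l$ includes $\E[v_1v_2]$.

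It remains to bound $\E v_{12}$. For $l=0$ it equals $2H$. For $l\ge1$, use $x\log(x/y)-x+y\ge c(x-y)^2$ on $[c,C]$ to get
\[
H=\E\Big[WZ\log\frac{Z\bar Z}{\E_1Z\,\E_2Z}\Big]\ge c\,\E\big(Z^{12}-Z^1Z^2/\bar Z\big)^2 .
\]
So $\E v_{12}\le C(H+\E[v_1v_2])$. Substituting these bounds in \eqref{eq:almost} and rearranging proves the proposition. \qed

\section{Proof of Theorem \ref{thm:steps}}\label{sec:steps}

For $1\le l<L$, let $I^v_l$ and $I^e_l$ be $\E_\QQ\log(D_l/D_{l-1})$ for the vertex and the edge. They are nonnegative. Level $L$ contributes nothing, so telescoping gives
\begin{equation}\label{eq:tel}
\sum_l\frac{I_l^v}{m_l}=k\mathsf e-\Psi_v,\qquad\sum_l\frac{I^e_l}{m_l}=\mathsf e-\Psi_e\le C .
\end{equation}
Put $\phi_l=I_l^v-h_l-\frac k2I_l^e$.

\subsubsection*{Each step raises the potential:}
Let $\eta_n=\cA_{l,n+1}-\cA_{l,n}$. By \eqref{eq:f1}, \eqref{eq:f2} and Lemma~\ref{lem:H}(c),
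\[
f(\cA_{l,n+1})-f(\cA_{l,n})\ge\tfrac k2(1-\kappa)\|\eta_n\|^2 .
\]
By Theorem~\ref{thm:regen}, $f(\cA_{l,n})\to f(\cF_l)$. Also $H_v(\hat\cF_{l-1}^k)\ge H_v(\cF_{l-1}^k)$ by monotonicity. Recall that $H_v(\cF_{l-1}^k)$ already includes $\sigma$ when $\lambda=l$, so $H_v(\cF_l^k)-H_v(\cF_{l-1}^k)=I^v_l-h_l$. Hence
\begin{equation}\label{eq:asc}
0\le\tfrac k2(1-\kappa)\sum_n\|\eta_n\|^2\le f(\cF_l)-f(\cF_{l-1})\le\phi_l+\tfrac k2\kappa I_l^e .
\end{equation}
By \eqref{eq:tel} and \eqref{eq:asc},
\[
\frac k2\,\mathsf e-\sum_lh_l\ge\frac k2\,\mathsf e-\sum_l\frac{h_l}{m_l}=\cP(\zeta)+\sum_l\frac{\phi_l}{m_l}\ge\cP(\zeta)-C\kappa .
\]
This is the second assertion. The right side of \eqref{eq:asc} is nonnegative, so dividing it by $m_l$ only increases it. The first assertion therefore follows once we show that
\begin{equation}\label{eq:phi}
\sum_l\phi_l/m_l\le C\delta^{1/4}.
\end{equation}

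\subsubsection*{Shifting the hierarchy:}
Let $\zeta^\downarrow$ be the law of the leg with filtration $\cF_1,\dots,\cF_L,\cF_L$. Each old level $l\ge2$ now has exponent $rm_l$. The old level $1$ has exponent $0$ instead of $rm_1$, which costs $O(m_1)=O(\delta^2)$. So
\[
\Psi_e(\zeta^\downarrow,\zeta^\downarrow)=r^{-1}\Psi((K^e)^r)+O(\delta^2),\qquad\Psi_v((\zeta^\downarrow)^k)=r^{-1}\Psi^+((K^v)^r)+O(\delta^2).
\]
Here $\Psi^+$ is the cascade with $\lambda$ replaced by $\lambda+1$. By (C2),
\[
r^{-1}\Psi(K^r)=\Psi(K)-\delta\big(\E_D\log K-\Psi(K)\big)+O(\delta^2).
\]
The laws of $\lambda$ and $\lambda+1$ are at total variation distance $1/N$. So the coefficients of $\delta$ for $\Psi^+$ and for $\Psi$ differ by $O(1/N)$. Minimality and \eqref{eq:tel} give
\begin{equation}\label{eq:shift}
0\le\cP(\zeta^\downarrow)-\cP(\zeta)=\Psi^+(K^v)-\Psi_v-\delta\sum_l\frac{I^v_l-\frac k2I^e_l}{m_l}+O(\delta^{3/2}).
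\end{equation}

Let $K_l(\sigma)$ be the cascade of $K^v$ when $\sigma$ is known from the start, and let $A_l=\log(K_l(+)/K_l(-))$. Let $\mathsf g(x)$ be the relative entropy, with respect to the uniform law, of a spin with log-odds $x$.

Replacing $\lambda$ by $\lambda+1$ changes the exponent of the power mean of $K_\lambda(\sigma)$ over $\sigma$ from $m_\lambda$ to $m_\lambda/r$. The logarithm of that mean has derivative $\mathsf g(mA_\lambda)/m^2$ in the exponent $m$. So (C2) gives
\[
\Psi^+(K^v)-\Psi_v=\delta\,\E_\QQ\frac{\mathsf g(m_\lambda A_\lambda)}{m_\lambda}+O(\delta^2),\qquad\text{whereas}\qquad\sum_l\frac{h_l}{m_l}=\E_\QQ\frac{\mathsf g(m_\lambda A_{\lambda-1})}{m_\lambda}.
\]

Under the product measure, $\log K_l(\pm)$ are bounded supermartingales that do not depend on $\lambda$. Hence $\sum_l\E(A_l-A_{l-1})^2\le C$. Since $\lambda$ is uniform on $N$ values, (C1) gives $\E_\QQ|A_\lambda-A_{\lambda-1}|\le CN^{-1/2}$. Thus
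\[
\Psi^+(K^v)-\Psi_v=\delta\sum_lh_l/m_l+O(\delta^{5/4}),
\]
and \eqref{eq:shift} gives \eqref{eq:phi}. \qed

\section{Proof of Theorem \ref{thm:sim}}\label{sec:sim}

From $U_e$ we now keep only whether $e$ is cut. The rest is independent of all other variables. Both endpoints of an edge know its coupling and whether it is cut.

\subsection{The messages}
The \emph{private data} of a vertex at level $l$ consist of
\begin{itemize}
\item its spin, if $\lambda_v=l$,
\item $\cF_l$ on each subtree attached to it by a cut edge,
\item at level $0$, also $\lambda_v$ and the marks of its edges.
\end{itemize}
We use a finite-valued function of these data, which retains the spin and the vertex's own marks.

There is one phase for each level $0\le l<L$, and phase $l$ has $R_l\ge1$ rounds. In round $n$ of phase $l$, a vertex sends a message along each uncut edge. The message lists the level-$l$ private data of all vertices on the sender's side that can be reached from it by fewer than $n$ uncut edges. It can be computed from the sender's own data and the messages of the previous round. Under $\QQ$, all messages are well-defined random variables.

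Number the rounds $t=1,\dots,\tau$. On a leg, let $\cB_t$ be generated by the messages that it sends up to round $t$. Let $\cB_t^+\supset\cB_t$ be generated by the root's private data up to the current phase and the messages it has received from its children up to round $t$. With primes denoting the opposite leg, define the conditional mutual information
\[
\Delta_t=I_\QQ(\cB'_t\,;\,\cB_t^+\mid\cB'_{t-1},\cB_{t-1},\theta).
\]
In phase $0$ it vanishes, since level $0$ is not tilted. In general it is a mixed second difference of relative entropies of $\QQ$ with respect to $\PP\otimes\PP$. By (C1) and martingale convergence, it is continuous along increasing limits of the $\sigma$-algebras.

Consider round $n$ of phase $l\ge1$. Let $R_0,\dots,R_{l-1}\to\infty$, and refine the finite-valued functions. By Theorem~\ref{thm:regen},
\[
\cB_{t-1}\uparrow\cA_{l,n-1},\qquad\cB_t\uparrow\cA_{l,n},\qquad\cB_t^+\uparrow\cA_{l,n+1}.
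\]
With $\eta_n$ as in Section~\ref{sec:steps}, this gives
\[
\Delta_t\to\ip{\eta_{n-1}}{\eta_{n-1}+\eta_n}\le\tfrac32\|\eta_{n-1}\|^2+\tfrac12\|\eta_n\|^2 .
\]
Choose $R_{L-1},R_{L-2},\dots,R_0$ in this order, each large enough for the later phases. Then choose the finite-valued functions fine enough. By Theorem~\ref{thm:steps}, we can ensure that
\begin{equation}\label{eq:def}
\sum_t\Delta_t\le C\delta^{1/4}.
\end{equation}

\subsection{An ideal vertex}
On an uncut edge, write $a$ for the messages sent and $b$ for those received. Let $p(a_t\mid a_{<t},b_{<t})$ be the conditional law under $\QQ$, given also the coupling. By symmetry, it is the same in both directions. Conditional laws given null histories are chosen arbitrarily.

The \emph{ideal vertex} acts as follows. At the start of each phase it draws its private data, spin first, from their conditional law under $\QQ$ given all that it has seen. It sends the messages described above. Each uncut edge answers independently according to $p$. Let $\tilde\QQ$ be the law of everything the ideal vertex sees.

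Only the answers are drawn differently from $\QQ$. The chain rule, applied round by round and edge by edge, gives
\[
\KL(\QQ\|\tilde\QQ)\le k\sum_t\Delta_t .
\]
Write $p_t(a\|b)=\prod_{j\le t}p(a_j\mid a_{<j},b_{<j})$. The law under $\QQ$ of the transcript of an edge has relative entropy
\[
\sum_tI_\QQ(a_t;b_t\mid a_{<t},b_{<t},\theta)\le\sum_t\Delta_t
\]
with respect to $p_\tau(a\|b)p_\tau(b\|a)$.

Fix an uncut edge and its coupling. Let $q_t(a\|b)$ be the probability that the ideal vertex sends $a_1,\dots,a_t$ on this edge when it is fed $b$ there. In this probability, its other marks are random and its other edges answer according to $p$. Under $\tilde\QQ$, the transcript has law $q_\tau(a\|b)p_\tau(b\|a)$.

By \eqref{eq:def} and Pinsker's inequality, there is $\varepsilon_0=C\delta^{1/8}$ such that
\begin{equation}\label{eq:tv}
\|\QQ-\tilde\QQ\|_{\rm TV}\le\varepsilon_0,\qquad\E_\theta\big\|q_\tau(a\|b)p_\tau(b\|a)-p_\tau(a\|b)p_\tau(b\|a)\big\|_{\rm TV}\le\varepsilon_0 .
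\end{equation}

\subsection{The algorithm}
Put $\alpha=1-\sqrt{\varepsilon_0}$ and
\[
w_t(a\|b)=\alpha\,q_t(a\|b)\,\mathbf 1\{\alpha q_j(a\|b)\le p_j(a\|b)\text{ for all }j\le t\}.
\]
Note that $w_t\le p_t$.

Each vertex runs a private simulation of the ideal vertex, and outputs the simulated spin. Each of its uncut half-edges starts \emph{live} with probability $\alpha$, independently, and is \emph{dead} otherwise. In round $t$, the simulation produces a message $a_t$ for the half-edge, and the vertex proceeds as follows.
\begin{enumerate}
\item If $\alpha q_t>p_t$ on the simulated transcript, the half-edge becomes dead for good.
\item If it is live, the vertex sends $a_t$ and passes the real answer to the simulation.
\item If it is dead, the vertex draws the simulation's answer privately from $p$. On the real edge it sends a filler symbol. This is drawn with probability proportional to $p_t-w_t$, evaluated on the real transcript extended by that symbol.
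\end{enumerate}

\begin{lemma}\label{lem:exact}
Consider the part of the tree on one side of an uncut edge, and feed it any fixed sequence $b$ through that edge. Then it sends $a_1,\dots,a_t$ with probability exactly $p_t(a\|b)$.
\end{lemma}

\begin{proof}
We use induction on $t$. The first $t$ messages depend only on the first $t-1$ answers from the children. The subtrees of the children use independent randomness. By the induction hypothesis, they answer according to $p$. So on each other edge the simulation receives answers distributed according to $p$, whether that half-edge is live or dead.

Hence the probability of sending $a_1,\dots,a_t$ with the half-edge still live is $w_t(a\|b)$. By induction, the prefix $a_{<t}$ is sent with probability $p_{t-1}(a\|b)$. The part of this mass for which the half-edge is dead in round $t$ is
\[
p_{t-1}-\sum_{a_t}w_t=\sum_{a_t}(p_t-w_t).
\]
The filler rule assigns mass $p_t-w_t$ to each extension. The total is $p_t$.
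\end{proof}

By the lemma, the simulation at every vertex has law exactly $\tilde\QQ$.

Let $\mathcal E$ be the event that $\alpha q_t>p_t$ for some $t$. Split $\mathcal E$ according to the first such $t$. This shows that its probability under $p_\tau(a\|b)p_\tau(b\|a)$ is at most $\alpha\tilde\QQ(\mathcal E)$. Then \eqref{eq:tv} gives $(1-\alpha)\tilde\QQ(\mathcal E)\le\varepsilon_0$. So a half-edge is dead at the end with probability at most $2\sqrt{\varepsilon_0}$.

If an edge $uv$ is uncut and both its halves stay live, then the simulation at $u$ records the true spin of $v$. Together with \eqref{eq:tv}, this gives
\[
\E\log(1+\theta_{uv}\sigma_u\sigma_v)\ge\mathsf e-C(\kappa+\sqrt{\varepsilon_0}).
\]
Under $\QQ$, what a vertex has seen before drawing its spin is measurable at level $\lambda-1$. By convexity of relative entropy and \eqref{eq:tv},
\[
\E\xi_v\le\sum_lh_l+C\varepsilon_0 .
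\]
The theorem now follows from Theorem~\ref{thm:steps}. \qed

\section{Remaining Proofs}\label{sec:rest}

\subsection{Proof of Lemma \ref{lem:lor}}
(a) We have $K^e=1-y_Ly_L'$ with $y_L=\sqrt{|\theta|}\,\epsilon s$. Suppose that $(K_l^e)^{m_{l+1}}=1-\ip{y_l}{y_l'}$ for some $l\ge1$. Taking the $r$-th power and then averaging gives
\[
u_l=\bigoplus_{j\ge1}\sqrt{c_j}\,y_l^{\otimes j},\qquad y_{l-1}=\E[u_l\mid\cF_{l-1}].
\]
In particular $|u_l|^2\le\max|\theta|$ for $l\ge1$. At level $0$ we take $u_0=\bigoplus_j(m_1j)^{-1/2}y_0^{\otimes j}$. Then $|u_0|^2$ is the value of $-\log K_0^e$ at two equal types, so it is bounded by (C1).

The vector $u_l$ determines $y_l$. Its mean lists all moments of $y_l$, and these determine the law of a bounded random vector. So $y_{l-1}$ determines the conditional law of $y_l$. Injectivity follows by downward induction, and the same argument applies to $\E u_0$.

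(b) Given $\sigma$, the cascade factorises over the legs. After the sign reversal,
\[
(K^v_{\lambda-1})^{m_\lambda}=\tfrac12(B_+B'_-+B_-B'_+),
\]
where $B_\pm>0$ are functions of the first half and $B'_\pm$ are the same functions of the second. This is Lorentzian, with $w=(B_++B_-)/2$ and $u=(B_+-B_-)/(B_++B_-)$. Lower levels are obtained by fractional powers and averaging. \qed

\subsection{Proof of Proposition \ref{prop:tree}}
A minimiser $\zeta$ exists by compactness. Since $\theta$ is symmetric, $\cP$ depends only on the symmetrisation of $\zeta$. So we may take $\zeta$ flip invariant. The law $\BP\zeta$ is flip invariant too.

Let $\gamma=\BP\zeta-\zeta$. By Lemma~\ref{lem:lor}(b), $\log K_0^v=a+a'-\ip{u}{u'}$ as a function of the two halves. Hence $\Psi_v(\gamma^2,\zeta'^{\,k-2})\le0$ for every law $\zeta'$. So $\Psi_v$ is concave on the segment from $\zeta$ to $\BP\zeta$. With \eqref{eq:bp}, this gives
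\begin{align*}
\cP(\BP\zeta)-\cP(\zeta)&\le k\Psi_e(\BP\zeta,\gamma)-k\Psi_e(\zeta,\gamma)-\tfrac k2\Psi_e(\gamma,\gamma)\\
&=\tfrac k2\Psi_e(\gamma,\gamma)=-\tfrac k2\,\E_\theta\Big|\int u_0\,d\gamma\Big|^2 .
\end{align*}
By minimality and Lemma~\ref{lem:lor}(a), $\gamma=0$.

Let $\PP_0$ be the Markov chain of types with law $\zeta$. Let $\PP_{n+1}$ be the outgoing leg built from copies of $\PP_n$, with all types and marks recorded. Each $\PP_n$ is a leg of law $\zeta$.

The tilt and the outgoing types depend on the incoming legs only through their root types. So, by induction, $\PP_{n+1}$ restricted to depth $n$ is $\PP_n$. Let $\PP$ be the projective limit. Property (3) passes to the limit. For every $n$, the conditional law of the root type $X_{l+1}$ given the depth-$n$ part of $\cF_l$ is $X_l$. Martingale convergence gives property (2). \qed

\subsection{Proof of Lemma \ref{lem:H}}
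Part (a) follows from Jensen's inequality and martingale convergence.

(b) Whether an edge is cut is known, and is independent of the other variables. So the left side averages over the cuts exactly as $\sT$ does. Let $\cB$ be the field on the last leg.

For $l\ge1$, (C3) and Bayes' rule factorise the density of $\QQ$ on the given fields. One factor is the density of the tilt by $z$ on the first $k-1$ fields. The other is the density of the edge tilt on $\sT(\cA_1,\dots,\cA_{k-1})$ and $\cB$. Taking logarithms and $\QQ$-expectations, the two sides of (b) differ by a term that does not depend on $\cB$. This term vanishes on null combinations.

For $l=0$, expand the square of the conditional expectation of $\log z_0+\log K^e_0$. The terms involving $z_0$ again have means that do not depend on $\cB$.

(c) Consider the edge given $|\theta|$, or the vertex given $\lambda>l$. There are two independent, identically distributed sides, and each carries the same null combination $\sum_\cG c_\cG\cG$ of $\sigma$-algebras. For the vertex, this combination is $\eta^{\otimes j}\otimes\pi^{\otimes(k/2-j)}$.

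Let $l\ge1$. By Lemma~\ref{lem:lor},
\[
\E[Z\mid\cG,\cG']=w_\cG w'_{\cG'}(1-t),\qquad t=\ip{u_\cG}{u'_{\cG'}},
\]
where $w_\cG$ and $w_\cG u_\cG$ are conditional expectations given $\cG$ of fixed variables. Applying $\Theta$ gives
\[
w_\cG w'_{\cG'}\Big[(1-t)(\log w_\cG+\log w'_{\cG'})-t+\sum_{i\ge2}\frac{t^i}{i(i-1)}\Big].
\]
Every term outside the series is linear in $(w,wu)$ on at least one side. Since $W$ is measurable at level $l-1$, the mean of $W$ times such a term does not depend on the $\sigma$-algebra on that side. These terms therefore cancel. What remains is
\begin{equation}\label{eq:series}
\sum_{i\ge2}\frac1{i(i-1)}\,\E\big[W\ip{\Xi_i}{\Xi_i'}\big],\qquad\Xi_i=\sum_\cG c_\cG\,w_\cG u_\cG^{\otimes i}.
\end{equation}
The weight $W$ is a product of negative powers of Lorentzian kernels, so it is positive semidefinite. By the Schur product theorem, so is $W\ip{\Xi_i}{\Xi'_i}$. The mean of such a kernel at two i.i.d.\ points is nonnegative. So every term in \eqref{eq:series} is nonnegative.

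For $l=0$ we have $Z=a+a'-\ip u{u'}$. The same cancellation leaves only $\frac12\E\ip{\Xi_2}{\Xi_2'}\ge0$, with $w=1$.

Finally, consider the vertex given $\lambda\le l$. Then $\sigma$ is known, and $Z$ is a product over the legs. So $H_v$ is a sum of functions of one field each, and its mixed differences vanish.

(d) For the edge we have $w=1$. Take the combination $\cF_l-\cA$ and keep only the term $i=2$. The conditional mean of $\Xi_2$ given $\cA$ and the sign is $\Sigma=\mathrm{Cov}(u_l\mid\cA,\epsilon)$. Since $W\ge c$ and $\operatorname{tr}(\Sigma\Sigma')\ge0$,
\[
\|\cF_l-\cA\|^2\ge\tfrac12\E[W\operatorname{tr}(\Sigma\Sigma')]\ge c\,\E\|\Gamma_{|\theta|}\|_{\rm HS}^2 .
\]
This concludes the proof. \qed

\end{document}
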